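\documentclass[10pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\newcounter{num}
\newenvironment{thmlist}{\begin{list}{(\roman{num})}{\usecounter{num}\setlength{\leftmargin}{25pt}
\setlength{\itemindent}{0pt}\setlength{\labelwidth}{20pt}\setlength{\labelsep}{5pt}\setlength{\itemsep}{0in}}}{\end{list}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cps}{\mathbb{C}P}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bev}{b_{\mathrm{ev}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
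\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\divi}{\operatorname{div}}

\title{Finiteness of crepant resolutions of Ricci-flat K\"{a}hler cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A crepant resolution $Y$ of a Ricci-flat K\"{a}hler cone carries asymptotically conical Ricci-flat K\"{a}hler metrics, and
infinitely many such $Y$ are known in every dimension. We prove that in each dimension those with bounded even Betti numbers
fall into finitely many deformation families. In dimension three it is enough to bound $b_2(Y)$. The main step is the
inequality $\theta\geq c_n\bev(Y)^{1-n}$ between the volume density of the cone and the sum of the even Betti numbers of $Y$.
The exponent is optimal.

The cones may be irregular and may have non-isolated singularities. As an application, there are only finitely many conical
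symplectic resolutions of given dimension and Euler characteristic. Examples show that finiteness fails if resolutions are
replaced by smoothings.
\end{abstract}

\maketitle

\section{Introduction}

Recall that the metric cone $X=C(S)\cup\{o\}$ over a Sasaki-Einstein manifold $S$ of dimension $2n-1$ is Ricci-flat K\"{a}hler,
and is a normal affine variety. Suppose $\pi:Y\rightarrow X$ is a projective crepant resolution. By the work of
C. van Coevering~\cite{vC1} and R. Goto~\cite{Go}, every K\"{a}hler class on $Y$ contains a complete Ricci-flat K\"{a}hler metric
asymptotic to the cone. The asymptotic volume ratio of this metric is the \emph{volume density}
\[ \theta=\frac{\Vol(S)}{\Vol(S^{2n-1})}\in(0,1]. \]

For $n=2$ these manifolds are the minimal resolutions of $\C^2/\Gamma$ with $\Gamma\subset SU(2)$, studied by
P. Kronheimer~\cite{Kr}. There are at most three for each value of $b_2$, and $\theta=1/|\Gamma|$ is small only when $b_2$ is large.
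For $n\geq3$ no list is available. R. Conlon and H.-J. Hein~\cite{CH} classified the asymptotically conical Calabi-Yau
manifolds with a given cone, but the cones themselves are very numerous. In~\cite{vC2} van Coevering constructed infinite series
of resolutions from toric and hypersurface singularities, and computed their topology. Along each series the Betti numbers tend
to infinity. This article shows that this is unavoidable. Write
\[ \bev(Y)=\sum_{k\geq0} b_{2k}(Y). \]

\begin{thm}\label{thm:main}
Fix $n\geq2$ and $B$. The projective crepant resolutions $Y$ of $n$-dimensional Ricci-flat K\"{a}hler cones with $\bev(Y)\leq B$
belong to finitely many deformation families. They have finitely many diffeomorphism types, and $\theta$ takes finitely many
values on them. For $n=3$ the same holds under the assumption $b_2(Y)\leq B$.
\end{thm}

Here a \emph{deformation family} is a smooth morphism of quasi-projective varieties which is a $C^\infty$ fiber bundle over a
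connected base. In particular, the even Betti numbers of $Y$ bound its odd Betti numbers and the torsion in its homology.
The theorem rests on the following estimate, which says that $Y$ can collapse at infinity only by acquiring topology.

\begin{thm}\label{thm:main-vol}
There is a constant $c_n>0$, depending only on $n$, such that every projective crepant resolution $Y$ of an $n$-dimensional
Ricci-flat K\"{a}hler cone satisfies
\begin{equation}\label{eq:main-vol}
\theta\geq \frac{c_n}{\bev(Y)^{n-1}}\qquad\text{and}\qquad
\theta\geq \frac{1}{n^n\,1!\,2!\cdots n!\;\bev(Y)^{n}}.
\end{equation}
The exponent $n-1$ is optimal for every $n$.
\end{thm}

Both theorems are proved for algebraic cones with arbitrary, not necessarily isolated, singularities. The inequalities
(\ref{eq:main-vol}) hold for every Reeb vector, with no stability assumption (Theorem~\ref{thm:vol}). Finiteness needs only
K-semistability (Theorem~\ref{thm:finite}). In this generality the results apply to symplectic resolutions. Using a recent
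preprint of C. Xu and Z. Zhuang~\cite{XZ3} we get the following.

\begin{thm}\label{thm:main-symp}
Up to isomorphism of varieties, there are only finitely many conical symplectic resolutions of given dimension and Euler
characteristic.
\end{thm}

The closest earlier results on volume and topology concern toric cones. Y.-H. He, R.-K. Seong and S.-T. Yau~\cite{HSY} conjectured
a lower bound for the volume of a toric cone by the inverse of an Euler number. J. Moraga and H. S\"{u}{\ss}~\cite{MS} related this
to the Mahler conjecture. M. Abreu and L. Macarini~\cite{AM} proved that there are finitely many Gorenstein toric contact manifolds
with bounded mean Euler characteristic, and identified this invariant with half the Euler number of a toric crepant filling.
These results concern lattice polytopes, and we will see that no bound linear in $1/\bev(Y)$ holds for general cones when $n\geq3$.
For general cones, Xu and Zhuang~\cite{XZ2} proved boundedness \emph{assuming} a lower bound on the volume.
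Y. Namikawa~\cite{Nam} proved finiteness of conical symplectic varieties \emph{assuming} a bound on the weights.
We use both theorems. What is new here is that the topology of a resolution supplies their hypotheses.

The proof of Theorem~\ref{thm:main-vol} has two steps. One may assume that the Reeb vector generates a $\C^*$-action, under which
the holomorphic volume form has weight $A$. Let $X^\zeta$ be the fixed set of $\zeta\in\C^*$, and put
$\delta=\sum_\zeta\dim X^\zeta$. First, by counting weights at the fixed points in $Y$ we show that $\delta\leq A\,\bev(Y)$.
This count is a form of the McKay correspondence. Related relations between Reeb orbits and the cohomology of a filling appear
in~\cite{AM,MR,RZ}. Second, we show that $X$ carries $n$ algebraically independent functions of degree at most $n!\,\delta$.
This adapts the proof of J. Koll\'{a}r's effective base point free theorem~\cite{Kol1}. That proof uses the fact that a Hilbert
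polynomial has few zeros. Here we use instead that all Hilbert series on $X$ have a common denominator of degree $\delta$.

Section~\ref{sec:cones} contains the facts on Hilbert series. The two steps are carried out in Sections~\ref{sec:res}
and~\ref{sec:vol}, and the finiteness theorems are proved in Section~\ref{sec:finite}. In Section~\ref{sec:examples} we show that
the hypersurface examples of~\cite{vC2} attain the exponent $n-1$. We also exhibit infinitely many asymptotically conical
Calabi-Yau 3-folds with $b_2=b_3=1$ and $\theta\rightarrow0$. These are smoothings of cones, so Theorems~\ref{thm:main}
and~\ref{thm:main-vol} do not extend to all asymptotically conical Calabi-Yau manifolds. We do not know whether a bound on
$b_2(Y)$ suffices in Theorem~\ref{thm:main} when $n\geq4$.

\section{K\"{a}hler cones}\label{sec:cones}

\subsection{Definitions}

We work over $\C$ and use the terminology of~\cite{KM}.

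\begin{defn}
A \emph{cone} is a normal affine variety $X=\Spec R$ of dimension $n\geq2$, with an effective action of an algebraic torus $T$ and
a point $o$ which lies in the closure of every orbit. A \emph{crepant resolution} is a projective birational morphism
$\pi:Y\rightarrow X$ such that $Y$ is smooth, $K_X$ is $\Q$-Cartier, and $K_Y=\pi^*K_X$.
\end{defn}

All cones in this article are assumed to have a crepant resolution. So $X$ has canonical, hence rational, singularities.
By the base point free theorem~\cite[Theorem 3.24]{KM}, $K_X$ is Cartier. Thus $X$ is Gorenstein, and its canonical module is
generated by a $T$-eigenform $\Omega$. The form $\pi^*\Omega$ vanishes nowhere on $Y$.

Let $R=\bigoplus_\alpha R_\alpha$ be the weight decomposition, so that $R_0=\C$. A \emph{Reeb vector} is an element $\xi$ of the
real span of the cocharacter lattice with $\langle\alpha,\xi\rangle>0$ for all $\alpha\neq0$ such that $R_\alpha\neq0$.
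Let $A(\xi)$ be the $\xi$-weight of $\Omega$. It is the log discrepancy of the valuation defined by $\xi$, so it is positive. Set
\begin{equation}\label{eq:theta}
\vol(\xi)=\lim_{k\rightarrow\infty}\frac{n!}{k^n}\sum_{\langle\alpha,\xi\rangle\leq k}\dim R_\alpha,\qquad
\theta(X,\xi)=\left(\frac{A(\xi)}{n}\right)^n\vol(\xi).
\end{equation}
The function $\theta(X,\xi)$ is continuous in $\xi$ and invariant under scaling of $\xi$ (cf.~\cite{CS,LX}).
The pair $(X,\xi)$ is \emph{K-semistable} if the valuation defined by $\xi$ minimizes the normalized volume among all valuations
centered at $o$. In that case $n^n\theta(X,\xi)$ is the local volume of $o\in X$.

A Ricci-flat K\"{a}hler cone with Reeb vector field $\xi$ is K-semistable. It has $A(\xi)=n$, and $\theta(X,\xi)$ is the volume
density $\theta$ of the introduction~\cite{MSY,CS,LX}.

\subsection{Hilbert series}\label{subsec:hilb}

Suppose $\xi$ is a primitive integral Reeb vector. It generates an effective $\C^*$-action, and $R=\bigoplus_{j\geq0}R_j$ with
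$R_j=\{f: f(\lambda\cdot x)=\lambda^jf(x)\}$. We then call $X$ a \emph{graded cone}, and write $A=A(\xi)\geq1$.
A finitely generated graded $R$-module $M$ has a Hilbert series $H_M(t)=\sum_j\dim M_j\,t^j\in\Q(t)$. The \emph{degree} of a
rational function is the degree of the numerator minus that of the denominator.

The fixed set $X^\zeta$ of $\zeta\in\C^*$ is the common zero set of the homogeneous $f\in R$ with $\zeta^{\deg f}\neq1$.
It equals $\{o\}$ except for finitely many roots of unity. Define
\begin{equation}\label{eq:delta}
Q(t)=\prod_{\zeta}(1-\zeta t)^{\dim X^\zeta},\qquad \delta=\deg Q=\sum_\zeta\dim X^\zeta .
\end{equation}
The term $\zeta=1$ is included. The first lemma is elementary and of a well-known type.

\begin{lem}\label{lem:poles}
Let $M\neq0$ be a finitely generated graded $R$-module with $M_j=0$ for $j<0$. Then $Q\,H_M$ is a polynomial. Consequently
$M_j\neq0$ for some $j\leq\delta+\deg H_M$.
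\end{lem}
\begin{proof}
We show by induction on $\dim\Supp M$ that the order of the pole of $H_M$ at $\zeta^{-1}$ is at most $\dim X^\zeta$.
A graded prime filtration reduces this to the case $M=R/\mathfrak{p}$. If $V(\mathfrak{p})\subset X^\zeta$, the claim holds
because every pole has order at most $\dim V(\mathfrak{p})$. Otherwise there is a homogeneous $f\notin\mathfrak{p}$ with
$\zeta^{\deg f}\neq1$. Then $H_M=H_{M/fM}/(1-t^{\deg f})$, and the inductive hypothesis applies to $M/fM$.

So $Q\,H_M$ is a nonzero polynomial of degree $\delta+\deg H_M$. Since $Q(0)=1$, its lowest term is the lowest term of $H_M$.
\end{proof}

We will apply this to multiplier ideals (cf.~\cite[Chapter 9]{Laz}). Let $\fb\neq0$ be an ideal generated by elements of $R_N$,
and let $g\neq0$ be homogeneous. Let $\mu:X'\rightarrow X$ be a projective $\C^*$-equivariant log resolution of $\fb$ and $g$.
For a prime divisor $E\subset X'$ put
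\[ a_E=1+\ord_E(\mu^*\Omega)\geq1,\qquad \beta_E=\ord_E\fb,\qquad \gamma_E=\ord_Eg. \]
For real $c,\epsilon\geq0$ the multiplier ideal of $\fb^cg^\epsilon$ is the homogeneous ideal
\begin{equation}\label{eq:mult}
\cJ(c,\epsilon)=\{f\in R:\ \ord_Ef+a_E>c\beta_E+\epsilon\gamma_E\ \text{ for all }E\subset X'\}.
\end{equation}

\begin{lem}\label{lem:degree}
The Hilbert series of $\cJ(c,\epsilon)$ has degree at most $cN+\epsilon\deg g-A$. In particular $\deg H_R\leq-A$.
\end{lem}
\begin{proof}
Put $\kappa=cN+\epsilon\deg g$, $G=\sum_E(c\beta_E+\epsilon\gamma_E)E$ and $\cL=\cO_{X'}(K_{X'}-\lfloor G\rfloor)$.
Then $H^0(X',\cL)=\cJ(c,\epsilon)\,\Omega$. Since $-G$ is $\mu$-nef, the higher cohomology of $\cL$ vanishes by the relative
Kawamata-Viehweg theorem.

The cohomology groups of an equivariant coherent sheaf on $X'$ are finitely generated graded $R$-modules. The alternating sum
of their Hilbert series is a $\Z[t^{\pm1}]$-linear map from $K^{\C^*}(X')$ to $\Q(t)$. So the localization
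theorem~\cite{Tho} gives
\begin{equation}\label{eq:loc}
t^AH_{\cJ(c,\epsilon)}(t)=\sum_F\chi\left(F,\ \frac{\cL|_F}{\sum_k(-1)^k\Lambda^kN_F^*}\right).
\end{equation}
Here $F$ runs over the components of the fixed set in $X'$. They lie over $o$, so they are projective.

Fix $p\in F$. The components of $G$ through $p$ are invariant and cross normally. Choose a basis of eigenvectors of $T_p^*X'$,
of degrees $w_1,\ldots,w_n$, which includes their conormal directions. Let $g_i$ be the coefficient in $G$ of the component
corresponding to the $i$-th vector, with $g_i=0$ if there is none. The line bundle $\fb\cO_{X'}$ is generated by sections of
degree $N$, and $g\cO_{X'}$ is generated by $g$. Comparing the degrees of the fibers at $p$ gives $\sum_ig_iw_i=\kappa$.
Hence the fiber of $\cL$ at $p$ has degree
\[ \sum_i(1+\lfloor g_i\rfloor)w_i=\kappa+\sum_i(1-\{g_i\})w_i, \]
where $\{g_i\}$ is the fractional part. Now expand the term of $F$ in (\ref{eq:loc}) at $t=\infty$. The denominator is
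$t^{\sum_{w_i>0}w_i}$ times a unit of $K(F)[[t^{-1}]]$. So this term has degree at most
\[ \kappa+\sum_{w_i<0}(1-\{g_i\})w_i-\sum_{w_i>0}\{g_i\}w_i\leq\kappa. \]
This proves the first claim. The second is the case $c=\epsilon=0$.
\end{proof}

\section{Resolutions}\label{sec:res}

\subsection{The torus action}

The following is standard.

\begin{lem}\label{lem:lift}
The action of $T$ lifts to every crepant resolution $\pi:Y\rightarrow X$.
\end{lem}
\begin{proof}
Run a minimal model program over $X$, starting from an equivariant resolution~\cite{BCHM}. Since $T$ is connected, the result is
a $T$-equivariant $\Q$-factorial terminal model $Y'$. As $Y$ and $Y'$ are both minimal over $X$, they are isomorphic in
codimension one. A $\pi$-ample line bundle $H$ on $Y$ therefore determines a line bundle on the smooth locus of $Y'$.
After replacing $H$ by a power, this bundle is $T$-linearizable. So $T$ acts on $\bigoplus_kH^0(Y,H^k)$, and $Y$ is the
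$\Proj$ of this $R$-algebra.
\end{proof}

For the rest of this section $X$ is a graded cone and $\pi:Y\rightarrow X$ is a crepant resolution. Since $\pi$ is proper,
$\lim_{\lambda\rightarrow0}\lambda\cdot y$ exists for every $y\in Y$. The limit as $\lambda\rightarrow\infty$ exists precisely
when $\pi(y)=o$. The components $F$ of the fixed set are smooth and projective. Let $w_1(F),\ldots,w_n(F)$ be the weights of
the tangent bundle of $Y$ along $F$. Because $\pi^*\Omega$ vanishes nowhere and has weight $A$, we have
\begin{equation}\label{eq:sum}
\sum_{i=1}^n w_i(F)=A\qquad\text{for every }F.
\end{equation}
This is the main use of crepancy.

By the Bia{\l}ynicki-Birula decomposition~\cite{BB}, the cohomology of $Y$ is the direct sum of the cohomologies of the $F$,
with even shifts of degree. Moreover $H^*(Y,\Q)\cong H^*(\pi^{-1}(o),\Q)$. See~\cite[\S1]{HRV} for both statements. In particular
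\begin{equation}\label{eq:BB}
\bev(Y)=\sum_F\bev(F).
\end{equation}

\subsection{Isotropy at infinity}

For $\zeta\in\C^*$ the fixed set $Y^\zeta$ is smooth, possibly disconnected, and contains every $F$. Put
\[ U^\zeta=Y^\zeta\setminus\pi^{-1}(o),\qquad D^\zeta=U^\zeta/\C^*. \]
The action on $U^\zeta$ has finite stabilizers, and $D^\zeta$ is projective over $\Proj R$. So $D^\zeta$ is a disjoint union of
projective varieties with quotient singularities. It is empty for all but finitely many $\zeta$.

\begin{prop}\label{prop:count}
We have $\displaystyle\sum_{\zeta}\bev(D^\zeta)=A\,\bev(Y)$.
\end{prop}
\begin{proof}
For a variety $V$ consider the even part of the weight polynomial,
\[ p_V(q)=\sum_{i,k}(-1)^i\dim\operatorname{Gr}^W_{2k}H^i_c(V,\Q)\,q^k. \]
It is additive for decompositions into locally closed subsets, and $p_{V\times\C}=q\,p_V$. If $V$ is projective with quotient
singularities, its cohomology is pure and $p_V(1)=\bev(V)$. If we stratify $U^\zeta$ by stabilizers, each stratum is a principal
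bundle for a quotient of $\C^*$ by a finite group. Hence $p_{U^\zeta}=(q-1)\,p_{D^\zeta}$.

The weights of the tangent bundle of $Y^\zeta$ along $F$ are the $w_i(F)$ with $\zeta^{w_i(F)}=1$. Let $n^+_F(\zeta)$ and
$n^-_F(\zeta)$ be the numbers of positive and of negative ones. Taking limits as $\lambda\rightarrow0$ decomposes $Y^\zeta$ into
affine space bundles of rank $n_F^+(\zeta)$ over the $F$. Taking limits as $\lambda\rightarrow\infty$ decomposes
$Y^\zeta\cap\pi^{-1}(o)$ into affine space bundles of rank $n_F^-(\zeta)$. Subtracting gives
\[ (q-1)\,p_{D^\zeta}(q)=\sum_Fp_F(q)\left(q^{n_F^+(\zeta)}-q^{n_F^-(\zeta)}\right). \]
Divide by $q-1$ and set $q=1$ to get
\[ \bev(D^\zeta)=\sum_F\bev(F)\left(n_F^+(\zeta)-n_F^-(\zeta)\right). \]
A weight $w\neq0$ satisfies $\zeta^w=1$ for exactly $|w|$ values of $\zeta$. Therefore
$\sum_\zeta(n_F^+(\zeta)-n_F^-(\zeta))=\sum_iw_i(F)$. The proposition follows from (\ref{eq:sum}) and (\ref{eq:BB}).
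\end{proof}

To pass from $Y$ to $X$ we need the next lemma. When $X$ has an isolated singularity it is obvious.

\begin{lem}\label{lem:onto}
For every root of unity $\zeta$ we have $\pi(Y^\zeta)=X^\zeta$.
\end{lem}
\begin{proof}
Let $x\in X^\zeta$, and let $c$ be the log canonical threshold of $\fm_x$. The multiplier ideal of $\fm_x^c$ on $X$ is radical with
zero set $\{x\}$, so it is $\fm_x$. Let $\cJ_Y$ be the multiplier ideal of $(\fm_x\cO_Y)^c$ on $Y$. Both ideals can be computed on
one log resolution dominating $Y$. Since $\pi$ is crepant, the relative Kawamata-Viehweg theorem gives $\pi_*\cJ_Y=\fm_x$ and
$R^i\pi_*\cJ_Y=0$ for $i>0$. Also $R\pi_*\cO_Y=\cO_X$.

It follows that the $\zeta$-invariant projective scheme $Z\subset Y$ defined by $\cJ_Y$, which is supported in $\pi^{-1}(x)$, has
$H^0(Z,\cO_Z)=\C$ and no higher cohomology. So the Lefschetz number of $\zeta$ on $\cO_Z$ is $1$. For an automorphism of finite
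order of a projective scheme without fixed points this number is zero~\cite{BFQ}. Thus $\zeta$ has a fixed point in $\pi^{-1}(x)$.
\end{proof}

\begin{cor}\label{cor:delta}
We have $\delta\leq A\,\bev(Y)$.
\end{cor}
\begin{proof}
Suppose $X^\zeta\neq\{o\}$. By Lemma~\ref{lem:onto}, $D^\zeta$ is nonempty and $\dim X^\zeta\leq\dim D^\zeta+1$. The powers of an
ample class show that $\dim D^\zeta+1\leq\bev(D^\zeta)$. Now sum over $\zeta$ and apply Proposition~\ref{prop:count}.
\end{proof}

\section{Volume bounds}\label{sec:vol}

\subsection{Functions of small degree}

Let $X$ be a graded cone. For an integer $k\geq0$ let $\fa_k\subset R$ be the ideal generated by $R_1,\ldots,R_k$, with $\fa_0=0$.

\begin{prop}\label{prop:nonvan}
Let $W$ be an irreducible component of $V(\fa_k)$ of codimension $i<n$ in $X$. Then there is a homogeneous $f\in R$ with
$1\leq\deg f\leq ik+\delta$ which does not vanish identically on $W$.
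\end{prop}
\begin{proof}
If $i=0$, apply Lemma~\ref{lem:poles} to $\fm_o$. Its Hilbert series $H_R-1$ has degree at most $0$ by Lemma~\ref{lem:degree}.
So assume $i\geq1$. Put $N=k!$, and let $\fb$ be generated by the powers $f^{N/j}$ with $f\in R_j$ and $1\leq j\leq k$.
Then $V(\fb)=V(\fa_k)$. Let $c$ be the log canonical threshold of $\fb$ at the generic point of $W$.

We claim that
\begin{equation}\label{eq:lct}
cN\leq ik.
\end{equation}
Indeed, some component $W'$ of $\pi^{-1}(W)$ maps onto $W$, and its codimension in $Y$ is at most $i$. The order of vanishing
along $W'$ is a divisorial valuation with center $W$ on $X$. Its log discrepancy is the codimension of $W'$, because $Y$ is smooth
and crepant. Its value on $\fb$ is at least $N/k$. This proves (\ref{eq:lct}).

Next we separate $W$ from the rest of $V(\fb)$. Take an equivariant log resolution of $\fb$. The images in $X$ of the prime
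divisors along which $\fb$ vanishes are finitely many invariant subvarieties of $V(\fb)$. Choose a homogeneous $g$ of positive
degree which does not vanish identically on $W$, but vanishes on each of these subvarieties that does not contain $W$.
Blowing up further over $\{g=0\}$, we get an equivariant log resolution $\mu:X'\rightarrow X$ of $\fb$ and $g$. In the notation of
Section~\ref{subsec:hilb}, each prime divisor $E\subset X'$ is of one of three types:
\begin{thmlist}
\item $\gamma_E>0$;
\item $\gamma_E=\beta_E=0$;
\item $\gamma_E=0$, $\beta_E>0$ and $\mu(E)=W$.
\end{thmlist}
In (iii) we used that $W$ is a component of $V(\fb)$. By the definition of $c$ we have $c\beta_E\leq a_E$ for all $E$ of type (iii),
with equality for at least one.

Choose $\epsilon>0$ with $\epsilon\deg g<1$ so that $c\beta_E+\epsilon\gamma_E\notin\Z$ for the finitely many $E$ of type (i).
For small $\eta>0$ compare the ideals
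\[ \cJ=\cJ(c,\epsilon)\ \subset\ \cJ'=\cJ(c-\eta,\epsilon) \]
using (\ref{eq:mult}). A divisor of type (i) imposes the same condition on both. A divisor of type (ii) imposes no condition.
A divisor of type (iii) imposes no condition on $\cJ'$. It imposes none on $\cJ$ if $c\beta_E<a_E$, and it imposes the condition
$\ord_Ef>0$ if $c\beta_E=a_E$. The last condition means that $f$ lies in the ideal $I_W$ of $W$. Hence
\[ \cJ=\cJ'\cap I_W,\qquad\text{and}\qquad g^m\in\cJ'\ \text{ for }m\gg0. \]
So $\cJ'/\cJ$ is a submodule of $R/I_W$. Its part $M$ of positive degree is nonzero, since it contains $g^m$.

By Lemma~\ref{lem:degree} and (\ref{eq:lct}), the Hilbert series of $\cJ$ and $\cJ'$ have degree less than $ik+1-A\leq ik$.
The series $H_M$ differs from $H_{\cJ'}-H_{\cJ}$ by a constant, so $\deg H_M\leq ik$. By Lemma~\ref{lem:poles}, $M$ has a nonzero
homogeneous element of degree at most $ik+\delta$. Any representative of it is the required function.
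\end{proof}

\begin{prop}\label{prop:functions}
Let $f_1\in R$ be any nonconstant homogeneous function. There are homogeneous $f_2,\ldots,f_n$ with $\deg f_i\leq i!\,\delta$ such
that $f_1,\ldots,f_n$ are algebraically independent. One can choose $f_1$ with $\deg f_1\leq\delta$.
\end{prop}
\begin{proof}
Define $k_0=0$ and $k_{i+1}=ik_i+\delta$. Then $k_1=\delta$, the sequence is nondecreasing, and $k_i\leq i!\,\delta$.
We claim that $V(\fa_{k_i})$ has codimension at least $i$ for $0\leq i\leq n$. Assume this for some $i<n$. A component of
$V(\fa_{k_{i+1}})$ of codimension at most $i$ would be a component of $V(\fa_{k_i})$ of codimension exactly $i$. This contradicts
Proposition~\ref{prop:nonvan}, and the claim follows by induction.

Let $S_i\subset R$ be the subalgebra generated by $R_1,\ldots,R_{k_i}$. Then $V(\fa_{k_i})$ is a nonempty fiber of
$X\rightarrow\Spec S_i$. So $S_i$ has transcendence degree at least $i$. Once $f_1,\ldots,f_{i-1}$ are chosen, one of the
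homogeneous generators of $S_i$ is therefore transcendental over them, and we take it as $f_i$. The last statement is the case $i=1$.
\end{proof}

The optimal exponent requires one function whose degree does not depend on $\delta$. This comes from C. Birkar's theorem on
complements.

\begin{lem}\label{lem:compl}
There is an integer $N_n\geq1$, depending only on $n$, such that $R_{N_nA}\neq0$ for every graded cone of dimension $n$.
\end{lem}
\begin{proof}
Let $P=\Proj R$. There is an ample $\Q$-divisor $L$ on $P$ with $R_j\cong H^0(P,\lfloor jL\rfloor)$ for all $j$~\cite{Dem}.
Write $L=\sum(p_i/q_i)P_i$ in lowest terms, and put $\Delta=\sum(1-1/q_i)P_i$. Since the canonical module of $R$ is generated in
degree $A$, the divisor $K_P+\Delta+AL$ is principal~\cite{Wat}. Since $X$ is klt, so is $(P,\Delta)$~\cite{Kol2}.

Thus $(P,\Delta)$ is a klt log Fano pair of dimension $n-1$ with standard coefficients. By~\cite[Theorem 1.7]{Bir} there are an
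integer $N_n$, depending only on $n$, and a boundary $\Delta^+\geq\Delta$ with $N_n(K_P+\Delta^+)\sim0$. The effective divisor
$N_n(\Delta^+-\Delta)$ differs from $N_nAL$ by a principal divisor. So $R_{N_nA}\neq0$.
\end{proof}

\subsection{The volume density}

\begin{thm}\label{thm:vol}
Let $X$ be an $n$-dimensional cone with a crepant resolution $Y$. Then for every Reeb vector $\xi$,
\[ \theta(X,\xi)\geq\frac{1}{n^n\,1!\,2!\cdots n!}\,\max\left\{\frac{1}{\bev(Y)^{n}},\ \frac{1}{N_n\,\bev(Y)^{n-1}}\right\}. \]
\end{thm}
\begin{proof}
By continuity and scale invariance we may assume that $\xi$ is integral and primitive. If $f_1,\ldots,f_n$ are homogeneous and
algebraically independent, then counting monomials in the $f_i$ in (\ref{eq:theta}) gives
\[ \vol(\xi)\geq\frac{1}{\deg f_1\cdots\deg f_n}. \]
By Proposition~\ref{prop:functions} and Corollary~\ref{cor:delta} we can take $\deg f_i\leq i!\,A\,\bev(Y)$ for all $i$.
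By Lemma~\ref{lem:compl} we can instead take $\deg f_1=N_nA$. In both cases the powers of $A$ cancel in
$\theta(X,\xi)=(A/n)^n\vol(\xi)$.
\end{proof}

This proves the inequalities of Theorem~\ref{thm:main-vol}. The optimality of the exponent is shown in Section~\ref{subsec:hyp}.

\section{Finiteness}\label{sec:finite}

\subsection{Families of cones}

We will use the following theorem, in the case of zero boundary.

\begin{thm}[{\cite[Theorem 1.1]{XZ2}}]\label{thm:XZ}
Fix $n$ and $\epsilon>0$. There are finitely many flat families of $n$-dimensional klt singularities over bases of finite type,
each with a fiberwise action of a torus $T_i$ making the fibers into cones, with the following property. Every K-semistable
$n$-dimensional $(X,\xi)$ with $\theta(X,\xi)\geq\epsilon$ is isomorphic to a fiber of one of them, together with a Reeb vector
of $T_i$.
\end{thm}

\begin{cor}\label{cor:XZ}
Fix $n$ and $\epsilon>0$. There are an integer $d$ and a finite set $\Sigma\subset\R$ with the following property. Let $(X,\xi)$ be
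a K-semistable $n$-dimensional cone with $\theta(X,\xi)\geq\epsilon$. Then the torus generated by $\xi$ has a primitive integral
Reeb vector $\xi'$ for which $R$ is generated in degrees at most $d$, and $\theta(X,\xi)$, $A(\xi')$, $\vol(\xi')$ lie in $\Sigma$.
\end{cor}
\begin{proof}
Stratify the bases in Theorem~\ref{thm:XZ} into connected affine pieces. Over each piece the coordinate ring is generated by
finitely many $T_i$-eigenfunctions. By flatness the multigraded Hilbert series of the fibers is constant. This series determines
the Reeb cone and the function $\vol$. For a Gorenstein fiber it also determines the weight of $\Omega$, by its functional
equation. So $\theta$ is the same function of the Reeb vector on all the Gorenstein fibers over the piece.

On a K-semistable fiber $\xi$ minimizes this function, and the minimizer is unique up to scale~\cite{XZ1}. Hence the ray of $\xi$
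depends only on the piece. For each piece choose one primitive integral Reeb vector $\xi'$ in the smallest rational subspace
containing this ray.
\end{proof}

\subsection{Families of resolutions}

To pass from cones to resolutions we compactify, and apply a theorem of D. Martinelli, S. Schreieder and L. Tasin.

\begin{thm}[{\cite[Theorem 6]{MST}}]\label{thm:MST}
Fix $n$, a rational number $v>0$ and a finite set $I\subset[0,1)\cap\Q$. The $n$-dimensional projective klt pairs $(Z,\Gamma)$ with
coefficients in $I$, such that $K_Z+\Gamma$ is nef and big with $(K_Z+\Gamma)^n=v$, form a bounded family.
\end{thm}

\begin{thm}\label{thm:finite}
Let $\mathcal{C}$ be a set of crepant resolutions $Y\rightarrow X$ of K-semistable cones $(X,\xi)$ of dimension $n$.
Then the following are equivalent.
\begin{thmlist}
\item $\bev(Y)$ is bounded on $\mathcal{C}$.
\item $\theta(X,\xi)$ is bounded away from zero on $\mathcal{C}$.
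\item The varieties $Y$ belong to finitely many deformation families.
\end{thmlist}
If they hold, $\theta(X,\xi)$ takes finitely many values on $\mathcal{C}$.
\end{thm}
\begin{proof}
Theorem~\ref{thm:vol} shows that (i) implies (ii), and clearly (iii) implies (i). Assume (ii). By Corollary~\ref{cor:XZ},
$\theta$ takes finitely many values. Grade each $X$ by the vector $\xi'$ of that corollary, and write $A=A(\xi')$. Fix a multiple
$m$ of $d!$ which is larger than all the values of $A$.

Let $\C^*$ act on $Y\times\C$, with weight $1$ on the coordinate $s$ of the second factor. Define
\[ \bar{Y}=\bigl((Y\times\C)\setminus(\pi^{-1}(o)\times\{0\})\bigr)/\C^*,\qquad D=\{s=0\}\subset\bar{Y}. \]
Then $\bar{Y}$ is projective over $\Proj R[s]$, the divisor $D$ is irreducible, and $\bar{Y}\setminus D\cong Y$. The action on $Y$
is effective, so the points with nontrivial stabilizer have codimension at least two. Thus $(\bar{Y},D)$ is locally the quotient
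of a smooth pair by a finite group acting freely in codimension one. In particular $(\bar{Y},\frac12D)$ is klt.

Contracting $\pi^*\Omega\wedge ds/s^{A+1}$ with the generator of the action gives a rational $n$-form on $\bar{Y}$ with divisor
$-(A+1)D$. So $K_{\bar{Y}}\sim-(A+1)D$. We also have $H^0(\bar{Y},kD)=R[s]_k\cong\bigoplus_{j\leq k}R_j$. The system $|mD|$ is base
point free, because it contains $s^m$ and a power of each generator of $R$. Hence $D$ is nef and $D^n=\vol(\xi')$.

Let $G\in|2mD|$ be general, and put $\Gamma=\frac12D+\frac12G$. Then $(\bar{Y},\Gamma)$ is klt, and
\[ K_{\bar{Y}}+\Gamma\sim_\Q(m-A-\tfrac12)D \]
is nef and big. Its volume takes finitely many values on $\mathcal{C}$. By Theorem~\ref{thm:MST} the pairs $(\bar{Y},\Gamma)$ form
a bounded family.

After stratifying the base and passing to finite covers, we may assume that the components of the boundary of this family have
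irreducible fibers. Then $D$ is a fiber of one of these components. Removing that component, we find that all the $Y$ are fibers
of finitely many quasi-projective morphisms. Keep only the smooth fibers, resolve the boundary, and stratify again. Each morphism
then has a smooth projective compactification whose boundary has normal crossings relative to the base. By Ehresmann's theorem it
is a $C^\infty$ fiber bundle. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Ricci-flat K\"{a}hler cones are K-semistable, so only the statement for $n=3$ remains. Since
$H^*(Y,\Q)\cong H^*(\pi^{-1}(o),\Q)$, we have $b_6(Y)=0$, and $b_4(Y)$ is the number of surfaces in $\pi^{-1}(o)$. These surfaces
are exceptional divisors. By the negativity lemma their classes in $H^2(Y,\Q)$ are linearly independent.
So $\bev(Y)\leq1+2b_2(Y)$.
\end{proof}

\subsection{Symplectic resolutions}

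A \emph{conical symplectic resolution} is a crepant resolution $Y\rightarrow X$ of a graded cone such that $Y$ has an algebraic
symplectic form $\omega$ of positive weight. Its odd cohomology vanishes (cf.~\cite[Proposition 2.5]{BPW}), so $\bev(Y)=\chi(Y)$.
We need three further results.
\begin{thmlist}
\item The variety $X$ has a torus action and a Reeb vector $\xi$, possibly different from the given one, such that $(X,\xi)$ is a
K-semistable cone~\cite[Theorem 1.2]{XZ3}.
\item On a K-semistable cone, a nonzero homogeneous $p$-form on the smooth locus has $\xi$-weight at least $pA(\xi)/n$. This
is~\cite[Theorem 1.6(2)]{XZ3}, applied to the valuation defined by $\xi$.
\item Up to isomorphism, there are finitely many conical symplectic varieties of given dimension whose coordinate rings are
generated in degrees at most $d$~\cite{Nam}.
\end{thmlist}

\begin{proof}[Proof of Theorem~\ref{thm:main-symp}]
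Take $\xi$ as in (i), and let $T$ be the torus it generates. By Lemma~\ref{lem:lift}, $T$ acts on $Y$. By Theorem~\ref{thm:vol},
$\theta(X,\xi)$ is bounded below in terms of $n$ and $\chi(Y)$. So Corollary~\ref{cor:XZ} gives a subgroup $\C^*\subset T$ for
which $R$ is positively graded and generated in degrees at most $d=d(n,\chi(Y))$.

We check that some symplectic form is homogeneous for this grading. Decompose $\omega$ into $T$-eigenforms. They are closed, and
they have distinct $\xi$-weights because $\xi$ generates $T$. By (ii) these weights are at least $2A(\xi)/n$. The units of $R$ are
constant, so $\omega^{n/2}$ is a nonzero constant multiple of $\pi^*\Omega$, which has weight $A(\xi)$. Let $\omega_0$ be the
component of $\omega$ of lowest weight. It follows that $\omega_0$ has weight exactly $2A(\xi)/n$ and that
$\omega_0^{n/2}=\omega^{n/2}$. So $\omega_0$ is a symplectic $T$-eigenform.

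By (iii) there are now finitely many possibilities for $X$. Each has finitely many projective crepant resolutions, since these are
minimal models over $X$ of a fixed resolution~\cite{BCHM}.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Hypersurface examples}\label{subsec:hyp}

For $k=mn$ consider
\[ X_k=\{x_0^n+\cdots+x_{n-1}^n+x_n^k=0\}\subset\C^{n+1}, \]
graded with weights $(m,\ldots,m,1)$. It is observed in~\cite{vC2} that successive point blow-ups give a crepant resolution $Y_k$.
For $k>n(n-1)$ the cone has a Ricci-flat K\"{a}hler metric with this Reeb direction, by the criterion of~\cite{BGK}.

The equation has degree $mn$, so $A=1$ and $\vol(\xi)=n\,m^{1-n}$. Hence
\[ \theta=k^{1-n}. \]
Let $Z\subset\cps^n$ and $F\subset\cps^{n-1}$ be the Fermat hypersurfaces of degree $n$. The substitution $y=x_n^m$ identifies
$D^1$ with $Z$. If $\zeta\neq1$ and $\zeta^m=1$, then $D^\zeta=\{x_n=0\}\cong F$. All other $D^\zeta$ are empty.
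So Proposition~\ref{prop:count} gives
\[ \bev(Y_k)=\bev(Z)+(m-1)\,\bev(F). \]
For $n=3$ this is $2m+7$, which agrees with the values $b_2=m+6$ and $b_4=m$ obtained from~\cite{vC2}.

As $k\rightarrow\infty$ the product $\theta\,\bev(Y_k)^{n-1}$ tends to $(\bev(F)/n)^{n-1}$. So the exponent $n-1$ cannot be
lowered. This completes the proof of Theorem~\ref{thm:main-vol}.

\subsection{Toric smoothings}

The following are instances of K. Altmann's smoothings of toric singularities~\cite{Alt}. For $k\geq1$ let $\C^*$ act on $\C^5$,
with coordinates $x_1,x_2,y_1,y_2,y_3$, by the weights $(1,-1,1,k,-k-1)$. The invariant function $x_1x_2-y_1y_2y_3$ defines a flat
family $\Spec\C[x,y]^{\C^*}\rightarrow\C$. Let $C_k$ be its fiber over $0$, and let $M_k$ be its fiber over $1$.

The fiber $C_k$ is the Gorenstein toric cone over the Minkowski sum of the triangle with vertices $(0,0),(1,0),(0,1)$ and the
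segment from $(0,0)$ to $(1,k)$. This is a pentagon with primitive edges and normalized area $2k+3$. So $C_k$ has an isolated
singularity, and it has a Ricci-flat K\"{a}hler cone metric by~\cite{FOW}. It also has a projective toric crepant resolution
(cf.~\cite{vC2}), with $\bev=2k+3$. Theorem~\ref{thm:finite} shows that $\theta(C_k)\rightarrow0$ as $k\rightarrow\infty$.

The fiber $M_k$ is the quotient of $V=\{x_1x_2-y_1y_2y_3=1\}$ by a free $\C^*$-action, so it is a smooth affine 3-fold.
The parameter of the family has the same torus weight as the function $x_1x_2$ on $C_k$. So the deformation has negative weight
in the sense of~\cite{CH}, and by that paper $M_k$ has a complete Ricci-flat K\"{a}hler metric asymptotic to $C_k$.

The variety $V$ does not depend on $k$. It is the Milnor fiber of a sum of two monomials in separate variables, so it has the
homotopy type of the join $S^1*(S^1\times S^1)$. Thus $V$ is 2-connected with $b_3(V)=2$. The homotopy and Gysin sequences of
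$V\rightarrow M_k$, with $H^j(M_k)=0$ for $j>3$, show that $M_k$ is simply connected and
\[ b_2(M_k)=b_3(M_k)=1. \]
So the $M_k$ are asymptotically conical Calabi-Yau 3-folds with fixed Betti numbers whose volume densities tend to zero.

\end{document}
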